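\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thmm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand\bR{{\mathbb R}}
\newcommand\cC{{\mathscr C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cU{{\mathcal U}}
\newcommand\bX{{\mathbf X}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fr{{\mathfrak r}}
\newcommand\fh{{\mathfrak h}}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial Mixing for Geodesic Flows in Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $\cC^\infty$ manifold of nonpositive sectional curvature. We prove that either its geodesic flow mixes polynomially with respect to Liouville measure, or its universal cover is a product or a symmetric space of higher rank. In particular the geodesic flow of every closed rank one manifold is ergodic.
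\end{abstract}
\maketitle

\section{Introduction and Results}

A hyperbolic flow has a direction which is neither expanded nor contracted, and a proof of a rate of mixing has to find cancellation in that direction. Dolgopyat~\cite{D} showed how to do so. His method gave exponential mixing for contact Anosov flows~\cite{Li}, hence for geodesic flows in negative curvature, and later for all smooth mixing Anosov flows in dimension three~\cite{TZ}. Butterley and Eslami~\cite{BE} carried it to skew products with discontinuities and no Markov structure (see also~\cite{BDL} for billiard flows). Their argument has two halves. The first is a dichotomy: cones are mostly transversal unless the system has a rigid form. The second turns transversality into oscillatory cancellation.

All of these results assume uniform expansion. The classical systems in which it fails are the geodesic flows of nonpositively curved manifolds, where an orbit may acquire further neutral directions and keep them for arbitrarily long. Here even ergodicity has been a well known problem (see~\cite{BM}). A vector has \emph{rank one} if its geodesic carries no nonzero perpendicular parallel Jacobi field, and a manifold has rank one if it has such a vector. Pesin~\cite{Pe}, Ballmann and Brin~\cite{BB} and Burns~\cite{Bu} proved that the flow is ergodic, indeed Bernoulli, on the open dense set of rank one vectors. They left open whether this set has full measure. For surfaces it does if the set of negative curvature has finitely many components~\cite{Wu}. The measure of maximal entropy and other equilibrium states are better understood~\cite{Kn,BCFT}. For Liouville measure, Lima, Matheus and Melbourne~\cite{LMM} obtained polynomial rates on surfaces whose curvature vanishes along one closed geodesic with a prescribed profile. We know of no earlier proof of ergodicity, or of any rate, for general rank one manifolds.

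Let $M$ be a closed connected $\cC^\infty$ Riemannian manifold of dimension $d=m+1\geq2$ with nonpositive sectional curvature. Let $\Phi^t$ be the geodesic flow on the unit tangent bundle $SM$ and let $\mu$ be the Liouville probability measure. The flow \emph{mixes polynomially} if for each $\alpha\in(0,1]$ there are $C,\zeta>0$ such that
\[
\abs{\mu(f\cdot g\circ\Phi^t)-\mu(f)\mu(g)}\leq C\,t^{-\zeta}\norm{f}_{\cC^\alpha}\norm{g}_{\cC^\alpha}
\qquad (t\geq1,\ f,g\in\cC^\alpha(SM)).
\]

\begin{thmm}\label{thm:main}
Let $M$ be as above. Either the geodesic flow mixes polynomially, or the universal cover of $M$ is a nontrivial Riemannian product or a symmetric space of rank at least two.
\end{thmm}

In the second case no vector has rank one, and the flow is known not to be ergodic~\cite{Ba2}. Together with~\cite{Pe,BB,Bu} the theorem therefore gives the following.

\begin{cor}
If $M$ has rank one, for instance if it is an orientable surface of genus at least two, then almost every vector has rank one and the geodesic flow is ergodic and Bernoulli.
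\end{cor}

The rate cannot be better than polynomial in general. If a surface contains a flat cylinder, the vectors near its middle at angle $O(1/t)$ to the closed geodesics stay there for time $t$. A bump function on this set has $\cC^1$ norm $O(t)$ and correlation of order $1/t$. Our exponent $\zeta$ depends on $M$ and is not explicit.

The proof has the same two halves as~\cite{BE}, but they need different tools. For the first we prove a rate in the mean ergodic theorem using no hyperbolicity at all. We start from the positivity behind the Pestov identity~\cite{GK,PSU}. That identity was applied to the ergodicity of frame flows in~\cite{CLMS}, and the recent announcement~\cite{OA} on triangular billiards prompted us to try it where hyperbolicity is absent. The identity needs derivatives, of which an invariant function has none. So, as in the theory of positive commutators~\cite{Mo,Ka}, we replace its first order multiplier by a bounded function of it. After a Fourier transform in the fibres of $TM$ the multiplier becomes the geodesic vector field itself. The loss of positivity can then be computed, in the manner of Fefferman and Phong~\cite{FP}, and it is just small enough to give ergodicity. The second Bianchi identity improves it by a power.

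For the second half we have no useful transversal regularity of the invariant foliations. The cancellation is obtained instead from the fact that unstable leaves do not cross.

Section~\ref{sec:inv} proves the rate in the ergodic theorem, and Section~\ref{sec:trans} deduces transversality outside a small set. Section~\ref{sec:prep} shows that a smoothing operator may be inserted in the middle of a long orbit. This rests on one oscillatory estimate (Proposition~\ref{prop:main}), which is proved in Section~\ref{sec:main}. Section~\ref{sec:rate} completes the proof of the theorem.

\section{Almost Invariant Functions}\label{sec:inv}

For the rest of the article we assume that the second alternative of Theorem~\ref{thm:main} fails. By the rank rigidity theorem~\cite{Ba,BS}, $M$ then has rank one. By the theorems of de~Rham and Berger--Simons~\cite{Si}, its holonomy group acts transitively on the unit sphere.

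Constants $C,c>0$ depend only on $M$ and may change from line to line. Unlabelled norms and inner products of functions are those of $L^2$. Let $X$ be the generator of the flow and let $U_tf:=f\circ\Phi^{-t}$.

\begin{prop}\label{prop:inv}
Suppose that $T\geq 1$ and that $f\in\cC^\infty(SM)$ satisfies $\mu(f)=0$, $\abs f\leq1$ and $\norm{Xf}\leq 1/T$. Then $\abs{\ip fg}\leq CT^{-c}\norm g_{\cC^1}$ for all $g\in \cC^1(SM)$.
\end{prop}

Let $A_T:=T^{-1}\int_0^TU_t\,dt$, so that $\norm{XA_T}\leq2/T$. Applying the proposition to a multiple of $A_T^*A_Tg$, for smooth $g$ of mean zero, gives
\begin{equation}\label{eq:ergodic}
\norm{A_Tg-\mu(g)}\leq CT^{-c}\norm g_{\cC^1}\qquad\text{for all } g\in\cC^1(SM).
\end{equation}
In particular the flow is ergodic. We now prove the proposition, and may take $T$ large.

The gradient of a function $u$ at $(x,\theta)\in SM$ consists of $Xu$, a horizontal part $Yu\in\theta^\perp$ and a vertical part $Vu\in\theta^\perp$. The operator $X$ acts on sections of $\theta^\perp$ by covariant differentiation and is skew-adjoint. Let $\Rm$ be the curvature tensor and $K:=-\Rm(\cdot,\theta)\theta\geq0$. The Jacobi equation takes the form \cite[\S2]{PSU}
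\begin{equation}\label{eq:comm}
VX=XV+Y,\qquad YX=XY+KV .
\end{equation}

\begin{lem}\label{lem:poincare}
$\norm{u-\mu(u)}\leq C(\norm{Xu}+\norm{Yu})$ for all $u\in\cC^1(SM)$.
\end{lem}
\begin{proof}
Since the holonomy is transitive, the flows of the horizontal lifts of vector fields on $M$ generate a transitive group of diffeomorphisms of $SM$. Let $z,z'\in SM$. By the orbit theorem~\cite{Su} there is a composition $\Psi_{\mathbf t}$ of finitely many such flows such that $\mathbf t\mapsto\Psi_{\mathbf t}(z)$ is a submersion at a parameter where its value is $z'$. For bounded $\mathbf t$ we have $\norm{u\circ\Psi_{\mathbf t}-u}\leq C(\norm{Xu}+\norm{Yu})$. Squaring and integrating in $\mathbf t$ bounds the integral of $\abs{u(y)-u(y')}^2$ over a neighbourhood of $(z,z')$. Finitely many such neighbourhoods cover $SM\times SM$.
\end{proof}

Introduce the hermitian forms
\[
q(u,w):=\ip{Vu}{Yw}+\ip{Yu}{Vw},\qquad p(u,w):=\ip{Yu}{Yw}+\ip{KVu}{Vw},
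\]
and write $p(u):=p(u,u)\geq \norm{Yu}^2$ and $\norm{u}_*:=\norm{Vu}+\norm{Yu}$. For any form $b$ let $b'(u,w):=b(Xu,w)+b(u,Xw)$. By~\eqref{eq:comm}, $q'=2p$ and
\[
p'(u,w)=2\ip{KVu}{Yw}+2\ip{KYu}{Vw}-\ip{\dot KVu}{Vw},
\]
where a dot denotes differentiation along the flow. With $B:=\ddot K+4K^2$, it follows that
\begin{equation}\label{eq:p2}
p''(u,w)=\ip{BVu}{Vw}+O\bigl(\norm{Yu}\norm w_*+\norm u_*\norm{Yw}\bigr).
\end{equation}
Let $\cD:=V^*BV$. Write $X=iH$ and $u_t:=u\circ\Phi^t$. Our bounded substitute for $X$ is
\[
G_\kappa u:=i\kappa\arctan(H/\kappa)u=\kappa\int_0^\infty e^{-\tau}\,\frac{u_{\tau/\kappa}-u_{-\tau/\kappa}}{2\tau}\,d\tau .
\]
For large $\kappa$, both $G_\kappa$ and $(1\pm X/\kappa)^{-1}$ map $\cC^\infty$ into $\cC^4$.

\begin{lem}\label{lem:FP}
There exists $\kappa_0\geq 1$ such that, for $\kappa\geq\kappa_0$, $u\in\cC^\infty(SM)$ and $w=(1+X/\kappa)^{-1}u$,
\[
\re q(u,G_\kappa u)\geq\tfrac14\,p(w)-C\kappa^{-2}\norm{\cD u}\norm u-C\kappa^{-3}\norm{Vu}^2 .
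\]
\end{lem}
\begin{proof}
Since $q'=2p$,
\[
\kappa\re\bigl(q(u,u_{\tau/\kappa})-q(u,u_{-\tau/\kappa})\bigr)=2\re\int_{-\tau}^0p(u_{s/\kappa},u_{(s+\tau)/\kappa})\,ds .
\]
Put $P(s,t):=p(u_{s/\kappa},u_{t/\kappa})$ and $\tilde w:=(1-X/\kappa)^{-1}u$. Then
\begin{align*}
\re q(u,G_\kappa u)&=\frac12\iint_{st<0}\frac{e^{-\abs s-\abs t}}{\abs s+\abs t}\,P\,ds\,dt,\\
\frac{p(w)+p(\tilde w)}2&=\frac12\iint_{st>0}e^{-\abs s-\abs t}\,P\,ds\,dt .
\end{align*}
The first kernel minus the second equals $(\partial_s+\partial_t)^2\Lambda$, where
\[
\Lambda(s,t):=e^{-\abs s-\abs t}\Bigl(-\frac18+\mathbf 1_{st<0}\,\frac{st}{4(\abs s+\abs t)}\Bigr).
\]
Indeed this holds in each open quadrant, and both $\Lambda$ and $(\partial_s+\partial_t)\Lambda$ are continuous across the half-axes. Integrate by parts twice, substitute $u_{s/\kappa}=(1+\partial_s)w_{s/\kappa}$, and integrate by parts again. We obtain
\begin{equation}\label{eq:exact}
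\re q(u,G_\kappa u)=\frac{p(w)+p(\tilde w)}2+\kappa^{-2}\iint\Lambda_1(s,t)\,p''(w_{s/\kappa},w_{t/\kappa})\,ds\,dt,
\end{equation}
with $\Lambda_1:=(1-\partial_s)(1-\partial_t)\Lambda$. This distribution is a function, because $\Lambda$ is Lipschitz and $\partial_t\Lambda$ is continuous in $s$ for $t\ne0$. With $\ell=\abs s+\abs t$ we have $\abs{\Lambda_1}\leq C(\ell+\ell^{-1})e^{-\ell}$, so $e^{\ell/2}\Lambda_1$ is integrable.

By~\eqref{eq:comm}, the sections $Vw_r$ and $Yw_r$ differ from $e^{rX}Vw$ and $e^{rX}Yw$ by at most $C\abs re^{C\abs r}\norm w_*$. Hence, for large $\kappa$, \eqref{eq:p2} gives
\[
p''(w_{s/\kappa},w_{t/\kappa})=\ip{BVw}{Vw_{(t-s)/\kappa}}+e^{\ell/2}\,O\bigl(\norm{Yw}\norm w_*+\kappa^{-1}\norm w_*^2\bigr).
\]
Write $w_{(t-s)/\kappa}=(1-X/\kappa)z$. Then $\norm z\leq\norm u$ and $\norm z_*\leq Ce^{\ell/2}\norm w_*$. We move the factor $1-X/\kappa$ across the inner product, commuting it with $V$, $B$ and $V$ in turn. This shows that
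\[
\ip{BVw}{Vw_{(t-s)/\kappa}}=\ip{\cD u}{z}+O(\kappa^{-1}e^{\ell/2}\norm w_*^2).
\]
The last term of~\eqref{eq:exact} is therefore at most
\[
C\kappa^{-2}\bigl(\norm{\cD u}\norm u+\norm{Yw}\norm w_*+\kappa^{-1}\norm w_*^2\bigr)
\]
in modulus. Finally $(1+X/\kappa)Vw=Vu-Yw/\kappa$, so $\norm w_*\leq\norm{Vu}+2\norm{Yw}$. Thus the last two terms contribute at most $C\kappa^{-1}\norm{Yw}^2+C\kappa^{-3}\norm{Vu}^2$, and the first of these is at most $p(w)/4$.
\end{proof}

Let $f$ be as in Proposition~\ref{prop:inv}. Fix a nonzero $\psi\in\cC_c^\infty((1,2),[0,1])$ and extend $f$ to $TM$ by $F(x,v):=\psi(\abs v)f(x,v/\abs v)$. In a local orthonormal frame with horizontal lifts $D_i$, the geodesic spray is $\bX=\sum v^iD_i$. We have $\norm{\bX F}\leq C/T$.

Let $\varphi(x,\xi)$ be the unitary Fourier transform of $F$ in $v$. This transform commutes with each $D_i$, because parallel transport is an isometry. Write $\xi=\rho\theta$ and regard $\varphi$ as a family of functions on $SM$ indexed by $\rho>0$. The operators $X,Y,V,\cD$ act on each member of the family, and we put $d\varrho:=\rho^m\,d\rho$. Each member has mean zero. Since $F$ is supported in $\abs v\leq2$, the derivatives of $\varphi$ in $\xi$ are bounded in $L^2(TM)$. So there is a function $\mathsf e(\rho)$ with
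\begin{equation}\label{eq:e}
\norm\varphi+\rho^{-1}\norm{V\varphi}+(1+\rho)^{-2}\bigl(\norm{\cD\varphi}+\norm{V^*KV\varphi}\bigr)\leq\mathsf e(\rho),
\qquad\int\mathsf e^2\,d\varrho\leq C .
\end{equation}
Let $\cE(w):=\norm{Xw}^2+p(w)$.

\begin{lem}\label{lem:energy}
Let $k\geq\kappa_0$, $\beta\in[\frac25,\frac12]$, $\kappa(\rho):=\max(k,\rho^\beta)$ and $w:=(1+X/k)^{-1}\varphi$. Then
\[
\int_0^k\frac{\cE(w)}{(1+\rho)^{3/2}}\,d\varrho\leq\frac{Ck}T+Ck^{2-1/\beta}+C\int_0^\infty\frac{k\,\norm{\cD\varphi}\norm\varphi}{\kappa^{3}(1+\rho)}\,d\varrho .
\]
\end{lem}
\begin{proof}
The Fourier transform of $\bX F$ is $i\mathcal Q\varphi$, where $\mathcal Q=\sum\partial_{\xi_i}D_i$. Horizontal and vertical covariant derivatives on $TM$ commute, so either may be integrated by parts:
\[
-\ip{\mathcal Q\varphi}{\varphi_1}=\ip{\nabla^h\varphi}{\nabla^v\varphi_1}=\ip{\nabla^v\varphi}{\nabla^h\varphi_1}.
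\]
In polar coordinates $\nabla^h=\theta X+Y$ and $\nabla^v=\theta\partial_\rho+\rho^{-1}V$. Adding the two expressions,
\[
-2\ip{\mathcal Q\varphi}{\varphi_1}=\int\Bigl(\ip{X\varphi}{\partial_\rho\varphi_1}+\ip{\partial_\rho\varphi}{X\varphi_1}+\rho^{-1}q(\varphi,\varphi_1)\Bigr)d\varrho .
\]
Let $a(\rho):=1-(1+\rho)^{-1/2}$ and $g(\rho,h):=a(\rho)\,k\arctan(h/\kappa(\rho))$. We take $\varphi_1=ig(\rho,H)\varphi=(ak/\kappa)G_\kappa\varphi$, which lies in $H^1(TM)$. Since $\abs g\leq2k$, the left side is $O(k/T)$. The two terms containing $\partial_\rho\varphi$ have opposite real parts, and so
\[
\int\Bigl(\ip{H\partial_\rho g(\rho,H)\varphi}{\varphi}+\frac{ak}{\rho\kappa}\re q(\varphi,G_\kappa\varphi)\Bigr)d\varrho\leq\frac{Ck}T .
\]
As $y\arctan y\geq y^2/(1+y^2)$,
\[
h\,\partial_\rho g\geq\frac{a'k}\kappa\cdot\frac{h^2}{1+h^2/\kappa^2}-k\kappa',\qquad\text{and}\qquad k\kappa'\leq k^{2-1/\beta}.
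\]
To the term in $q$ we apply Lemma~\ref{lem:FP}, noting that $a/\rho$ is comparable to $(1+\rho)^{-1}$. The last error in that lemma contributes at most $C\rho\kappa^{-3}\mathsf e^2\leq Ck^{-1/2}\mathsf e^2\leq Ck^{2-1/\beta}\mathsf e^2$ to the integrand. For $\rho\leq k$ we have $\kappa=k$, and the positive terms are at least $c(1+\rho)^{-3/2}\cE(w)$. For $\rho>k$ we discard them.
\end{proof}

If $\beta=\frac12$ the last integral in Lemma~\ref{lem:energy} is bounded, by~\eqref{eq:e}. To gain a power we must show that $\cD\varphi$ is smaller than~\eqref{eq:e} suggests. For $v,\eta\in T_xM$ let
\begin{gather*}
\fr:=\Rm(v,\eta)\eta,\qquad \fr':=(\nabla_v\Rm)(v,\eta)\eta,\\
\fk:=-\ip{\fr}{v}\geq0,\qquad \fh:=-\ip{(\nabla^2_{\eta,\eta}\Rm)(v,\eta)\eta}{v}.
\end{gather*}
On bounded sets $\abs\fr^2\leq C\fk$, since $K\geq0$. We extend $K(x,\theta)$ and $B(x,\theta)$ by zero on $\theta$. Then $\ip{B(x,\eta)v}{v}=\fh+4\abs\fr^2$ for unit $\eta$.

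\begin{lem}\label{lem:flat}
For every small $\epsilon>0$ there is $Z\subset SM$ with $\mu(Z)\leq C\epsilon$ such that, for $(x,v)\in SM\setminus Z$ and $\abs\eta=1$,
\[
\abs\fh\leq C\epsilon+\epsilon^{-C}(\fk+\abs{\fr'}^2).
\]
\end{lem}
\begin{proof}
Let $e$ be a fixed smooth function on $SM$ and let $s$ be small. We claim that, for $z$ outside a set of measure $Cs$,
\begin{equation}\label{eq:sublevel}
\abs{e(z)}\leq s^8\quad\Longrightarrow\quad\abs e\leq Cs^3\text{ on the ball of radius $s$ about $z$}.
\end{equation}
Suppose that this fails at $z$, and work in a chart. By Taylor's formula a first or second derivative of $e$, in one of finitely many fixed directions, has modulus at least $s^2$ at $z$. It then has modulus at least $s^2/2$ on the grid cube of side $cs^2$ containing $z$. Each line in that direction meets $\{\abs e\leq s^8\}$, within the cube, in length at most $Cs^3$. So this set fills a proportion at most $Cs$ of the cube, which proves the claim.

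Put $\delta_0:=\epsilon$, $s_i:=\delta_i^{d+1}$ and $\delta_{i+1}:=s_i^9$ for $0\leq i\leq d$. Let $\lambda_1\geq\dots\geq\lambda_d=0$ be the eigenvalues of $K$, and let $e_1,\dots,e_d$ be their elementary symmetric functions, which are smooth on $SM$. Let $Z$ be the union of the exceptional sets in~\eqref{eq:sublevel} for all the $e_j$ and $s_i$.

Fix $z=(x,v)\notin Z$. For some $i$ the operator $K(z)$ has no eigenvalue in $[\delta_{i+1},\delta_i)$. Write $\delta=\delta_i$, $s=s_i$, and let $r<d$ be the number of eigenvalues which are at least $\delta$. Then $e_{r+1}(z)\leq s^8$. On the ball of radius $s$ about $z$ we therefore have $\lambda_1,\dots,\lambda_r\geq\delta/2$ and $\lambda_{r+1}\leq C\delta^{-r}s^3\leq C\epsilon s^2$.

Transport $v$ and $\eta$ in parallel along the geodesic $t\mapsto\exp_x(t\eta)$. Let $K_t$ be the operator $-\Rm(\cdot,v)v$ along it, written in a parallel frame. For $\abs t\leq s$,
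\[
0\leq\ip{K_t\eta}{\eta}\leq C\epsilon s^2+2\delta^{-1}\abs{K_t\eta}^2
\leq C\epsilon s^2+C\delta^{-1}\bigl(\fk+s^2\abs{K_0'\eta}^2+s^4\bigr).
\]
The second derivative of $\ip{K_t\eta}\eta$ at $0$ is $\fh$. A second difference with step $s$ thus gives $\abs\fh\leq C\epsilon+\epsilon^{-C}(\fk+\abs{K_0'\eta}^2)$. Finally, for any unit vector $n$, the second Bianchi identity reads
\[
(\nabla_\eta\Rm)(\eta,v,v,n)+(\nabla_v\Rm)(\eta,v,n,\eta)+(\nabla_n\Rm)(\eta,v,\eta,v)=0 .
\]
The first term is $-\ip{K_0'\eta}n$ and the second is $\ip{\fr'}n$. The third is a first derivative of the smooth nonnegative function $\fk$, and so is $O(\fk^{1/2})$. Hence $\abs{K_0'\eta}^2\leq C(\fk+\abs{\fr'}^2)$.
\end{proof}

\begin{lem}\label{lem:gain}
There exists $\gamma\in(0,\frac12]$ such that $\int_N^{2N}\norm{\cD\varphi}^2d\varrho\leq CN^{4-2\gamma}$ whenever $1\leq N\leq\sqrt T$.
\end{lem}
\begin{proof}
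Let $w:=(1+X/T)^{-1}\varphi$, so that $\varphi-w=Xw/T$. Lemma~\ref{lem:energy} with $k=T$ and $\beta=\frac12$ gives
\begin{equation}\label{eq:pass1}
\int_0^{5N}\cE(w)\,d\varrho\leq CN^{3/2},\qquad\int_0^{5N}\norm{\varphi-w}^2d\varrho\leq CN^{3/2}T^{-2}.
\end{equation}

We use semiclassical calculus in each fibre, with parameter $1/N$. For a smooth compactly supported symbol $a(x,v,\eta)$ let $\Op(a):=a(x,v,-i\partial_v/N)$. Fix a smooth radial window supported in the ball of radius $\frac12$, rescale it by $N^{-1/2}$ and normalise it in $L^2$. Let $\nu$ be the measure in $(x,v,\eta)$ given by the squared modulus of the windowed Fourier transform of $F(x,\cdot)$, at position $v$ and frequency $N\eta$. It is supported in $\frac12\leq\abs v\leq3$. Since $\abs F\leq1$, Plancherel's theorem shows that its marginal in $(x,v)$ has bounded density. We use the standard facts~\cite{CF,Zw}
\begin{equation}\label{eq:calculus}
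\begin{gathered}
\Op(a)^*\Op(b)=\Op(\bar ab)+O(N^{-1}),\\
\ip{\Op(a)F}F=\int a\,d\nu+O(N^{-1/2}).
\end{gathered}
\end{equation}
Only finitely many fixed symbols occur, and we suppress cutoffs in $\abs v$ which equal one for $\abs v\leq3$. Let $\chi\geq0$ be a smooth function of $\abs\eta=\rho/N$, supported in $[\frac12,3]$ and equal to one on $[1,2]$.

\emph{The measure $\nu$ is concentrated near flat planes.} We have
\[
\ip{KV\varphi}{V\varphi}=\ip{V^*KV\varphi}{\varphi-w}+\ip{KV\varphi}{Vw}.
\]
So \eqref{eq:e} and~\eqref{eq:pass1} give $\int\chi^2\ip{KV\varphi}{V\varphi}\,d\varrho\leq CN^{7/4}$. Now $V\varphi$ is the part of $\rho\nabla_\xi\varphi$ orthogonal to $\xi$, and $\nabla_\xi\varphi$ is the transform of $-ivF$. By~\eqref{eq:calculus},
\begin{equation}\label{eq:nu1}
\int\chi^2\,\fk\,d\nu\leq CN^{-1/4}.
\end{equation}

\emph{The measure $\nu$ is almost invariant.} Let $a$ be supported in $\abs\eta\leq3$. Let $\dot a$ be its derivative along the geodesic of $v$, with $v$ and $\eta$ parallel. Put $A:=\tilde\chi\Op(a)\tilde\chi$, where $\tilde\chi$ is a smooth radial Fourier multiplier equal to one for $\abs\eta\leq4$ and to zero for $\abs\eta\geq5$. Then
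\[
[\bX,A]=\sum v^i[D_i,A]+\sum[v^i,A]D_i=\tilde\chi\Op(\dot a)\tilde\chi+O(N^{-1})+O(N^{-1})\nabla^h .
\]
Let $W$ be the function whose fibre transform is $\mathbf 1_{\rho\leq5N}w$. By~\eqref{eq:pass1}, $\norm W\leq C$ and $\norm{\nabla^hW}\leq CN^{3/4}$, and so $\ip{[\bX,A]W}W=\int\dot a\,d\nu+O(N^{-1/4})$. On the other hand
\[
\ip{[\bX,A]W}W=\ip{\bX AW}W+\ip W{\bX A^*W}.
\]
The function $\bX AW$ has norm $O(N^{3/4})$ and its transform is supported in $\rho\leq5N$. Therefore
\[
\ip{\bX AW}W=\ip{\bX AW}F+O(N^{3/2}/T)=-\ip{AW}{\bX F}+O(N^{3/2}/T)=O(N^{-1/2}).
\]
The same holds for $A^*$, and so $\int\dot a\,d\nu=O(N^{-1/4})$. Take $a=\chi^2\ip\fr{\fr'}$, for which $\dot a=\chi^2(\abs{\fr'}^2+O(\fk^{1/2}))$. With~\eqref{eq:nu1} we obtain
\begin{equation}\label{eq:nu2}
\int\chi^2\abs{\fr'}^2d\nu\leq CN^{-1/8}.
\end{equation}

\emph{Conclusion.} We have $\cD\varphi=-\rho^2\sum B_{ij}\partial_{\xi_i}\partial_{\xi_j}\varphi+O(\rho\abs{\nabla_\xi\varphi})$. Hence~\eqref{eq:calculus} gives
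\[
N^{-4}\int\chi^2\norm{\cD\varphi}^2d\varrho\leq C\int\chi^2(\abs\fh+\fk)\,d\nu+CN^{-1/2}.
\]
Apply Lemma~\ref{lem:flat} to $v/\abs v$ and $\eta/\abs\eta$. The exceptional set has $\nu$-measure at most $C\epsilon$, because the marginal of $\nu$ is bounded. By \eqref{eq:nu1} and~\eqref{eq:nu2} the right side is at most $C\epsilon+\epsilon^{-C}N^{-1/8}$. It remains to take $\epsilon$ to be a small negative power of $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
Use Lemma~\ref{lem:energy} again, now with $k=T^{1/20}$ and $\beta=\frac12-\frac\gamma8$. The first two terms on the right are $O(T^{-c})$. We split the integral into three parts. The range $\rho\leq1$ contributes $O(k^{-2})$. By Lemma~\ref{lem:gain}, a dyadic range $[N,2N]$ with $N\leq\sqrt T$ contributes at most
\[
C\kappa(N)^{-2}N^{1-\gamma}\leq CN^{-\gamma/2}k^{-c},
\]
because $N\leq\kappa(N)^{1/\beta}$ and $1-\gamma/2<2\beta$. For $\rho\geq\sqrt T$ the integrand is at most $Ck\rho^{1-3\beta}\mathsf e^2\leq CT^{-1/20}\mathsf e^2$. So the right side is $O(T^{-c})$.

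Since $w$ has mean zero and $\varphi=w+Xw/k$, Lemma~\ref{lem:poincare} gives $\norm\varphi^2\leq C\cE(w)$. Hence $\int_0^\infty(1+\rho)^{-2}\norm\varphi^2d\varrho\leq CT^{-c}$. Extend $g$ to $TM$ in the same way as $f$. Its transform $\varphi_g$ satisfies $\int(1+\rho)^2\norm{\varphi_g}^2d\varrho\leq C\norm g^2_{\cC^1}$, and $\ip fg$ is a fixed multiple of $\int\ip\varphi{\varphi_g}\,d\varrho$.
\end{proof}

\section{Transversality}\label{sec:trans}

Horospheres are $\cC^2$ hypersurfaces~\cite{HI}. Their normal vectors form the continuous invariant foliations $W^u$ and $W^s$ of $SM$. The second fundamental form $\cU^u(z)\geq0$ of the unstable horosphere is continuous in $z$ and solves $\dot\cU+\cU^2=K$. Unstable Jacobi fields satisfy $\dot J=\cU^uJ$, so the backward flow does not increase horospherical distance.

As in~\cite{BCFT} we measure hyperbolicity by the least eigenvalue of $\cU^u$. A vector in the kernel of $\cU^u(z)$ generates a parallel Jacobi field on the backward orbit of $z$. Hence $\cU^u$ is positive definite far enough along the orbit of a rank one vector. Fix a small $r_0>0$ and a smooth $\vartheta\geq0$, not identically zero, such that $\cU^u\geq\vartheta(z)$ on the leaf ball of radius $3r_0$ about each $z$. Let $W^u_{\rm loc}(z)$ be the leaf ball of radius $r_0$. With $c_0:=\mu(\vartheta)/4$, define the closed sets
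\[
\Gamma^u_L:=\Bigl\{z:\int_0^t\vartheta(\Phi^{-s}z)\,ds\geq c_0t-L\ \text{ for all }t\geq0\Bigr\}.
\]
The parameter $L$ is always large. Then $\Phi^s\Gamma^u_L\subset\Gamma^u_{2L}$ for $\abs s\leq1$.

\begin{prop}\label{prop:trans}
We have $\mu(SM\setminus\Gamma^u_L)\leq CL^{-c}$. If $z\in\Gamma_L^u$, then on $W^u_{\rm loc}(z)$:
\begin{enumerate}
\item $\Phi^{-t}$ multiplies horospherical lengths by at most $\min(1,e^{L-c_0t})$ for $t\geq0$;
\item $\cU^u\geq c/L$;
\item $\cU^u$ and the function
\[
\Delta(y):=\int_0^\infty\bigl(\operatorname{tr}\cU^u(\Phi^{-t}z)-\operatorname{tr}\cU^u(\Phi^{-t}y)\bigr)\,dt
\]
are $CL^3$-Lipschitz.
\end{enumerate}
\end{prop}
\begin{proof}
If $z\notin\Gamma^u_L$ then $A_t\vartheta(z)<\mu(\vartheta)/2$ for some dyadic $t\geq L/(2c_0)$. The first claim follows from~\eqref{eq:ergodic} and Chebyshev's inequality. Statement (1) follows from the choice of $\vartheta$. For (2), note that $\cU^u\geq c_0/2$ at some time in $[-2L/c_0,0]$, and that the Riccati equation gives $\frac d{dt}\cU^{-1}\leq1$.

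For (3), take two points at distance $\delta$ in the leaf. At time $-t$ their distance is at most $\delta(t):=C\delta\min(1,e^{L-c_0t})$. Choose parallel frames along the two geodesics which are asymptotic in the past. At time $-t$ these frames, and hence the two matrices of $K$, differ by at most $\delta_1(t):=C\delta(t)+C\int_t^\infty\delta(s)\,ds$. The difference $E=\cU_1-\cU_2$ solves
\[
\dot E=-\cU_1E-E\,\cU_2+K_1-K_2 .
\]
The homogeneous equation does not increase norms, and by (1) it forgets bounded data at $-\infty$. So $\norm{E(-t)}\leq\int_t^\infty\delta_1$. Both this bound at $t=0$ and its integral over $t\geq0$ are $O(L^3\delta)$.
\end{proof}

In particular the Lyapunov exponents transverse to the flow are nonzero almost everywhere, and these leaves are the unstable manifolds of Pesin theory. As $\mu$ is smooth, its conditional measures on them have density proportional to $e^{\Delta}$ with respect to horospherical volume (see \cite{BP} and \cite[\S6.1]{LY}).

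We call a Borel function $h$ \emph{$u$-regular at level $L$} if $\abs h\leq1$ and $\abs{h(y)-h(z)}\leq1/L$ for all $z\in\Gamma^u_L$ and $y\in W^u_{\rm loc}(z)$. For such $y$ and $z$,
\begin{equation}\label{eq:regular}
\abs{U_tf(y)-U_tf(z)}\leq Ce^{L-c_0t}\norm f_{\cC^1}\qquad(t\geq0).
\end{equation}
So $U_tf$ is $u$-regular at level $L$ if $\abs f\leq1$, $\norm f_{\cC^1}\leq e^L$ and $t\geq CL$. Reversing time defines $\cU^s\geq0$, $\Gamma^s_L$ and $s$-regularity, with the same properties.

\section{Preparation for the Main Estimate}\label{sec:prep}

Cover $SM$ by finitely many small flow boxes, each made of geodesics crossing a hypersurface $\Sigma\subset M$ transversally. In a box we use coordinates $(y,\eta,s)\in\bR^m\times\bR^m\times\bR$. Here $(y,\eta)\in T^*\Sigma$ records the crossing and $s$ is the time since the crossing. The measure $\mu$ is a constant multiple of $dy\,d\eta\,ds$.

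Choose smooth $\omega_i\geq0$, compactly supported in the boxes, with $\sum\omega_i^2=1$. Let $P_\epsilon$ be convolution with a product of two smooth, even, compactly supported probability densities, scaled to width $\epsilon$ in $(y,\eta)$ and to width $\sqrt\epsilon$ in $s$. Put
\[
\cK_\epsilon:=\sum_i\omega_iP_\epsilon\omega_i .
\]
This operator is a self-adjoint contraction of $L^2$ and is uniformly bounded on $L^\infty$. Its kernel is smooth, with $\cC^1$ norm at most $\epsilon^{-C}$.

\begin{prop}\label{prop:insert}
Let $\epsilon$ be small. If $h$ is $u$-regular and $h'$ is $s$-regular, both at level $1/\epsilon$, then $\abs{\ip{(1-\cK_\epsilon)h}{h'}}\leq C\epsilon^c$.
\end{prop}

In this section we reduce the proposition to Proposition~\ref{prop:main} below. It suffices to bound $\ip{(1-P_\epsilon)\omega h}{\omega h'}$ in one box. We take $L$ to be a small power of $1/\epsilon$, chosen at the end.

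In the box an unstable leaf has the form $\{\eta=\nabla S(y),\ s+S(y)=\text{const}\}$, where $S$ is the restriction to $\Sigma$ of a Busemann function. The same is true of stable leaves, with a change of sign of the Busemann function. We index unstable graphs $\eta=\nabla S_\alpha(y)$ by $\alpha$ and stable graphs by $\beta$. At a point $z=(y,\eta)$ of the respective graph,
\begin{equation}\label{eq:hess}
\nabla^2S_\alpha=H_0(z)+\Theta^{T}\cU^u\Theta,\qquad\nabla^2S_\beta=H_0(z)-\Theta^{T}\cU^s\Theta .
\end{equation}
Here $H_0$ is smooth, and $\Theta(z)$ is the invertible projection of $T_y\Sigma$ orthogonally to the velocity.

Tile $\bR^m$ by cubes $D$ of side $L^{-5}$. Let $y_D$ be the centre of $D$ and let $D^*$ be the concentric cube of three times the side. For each $D$ consider the unstable graphs over $D^*$ which come from points of $\Gamma^u_L\cap\operatorname{supp}\omega$ lying over $D$. They are pairwise disjoint, and we normalise $S_\alpha(y_D)=0$. By Section~\ref{sec:trans}, $\nabla^2S_\alpha$ is bounded and $CL^3$-Lipschitz. Moreover Lebesgue measure on the union of the graphs disintegrates as $J_\alpha(y)\,dy\,d\alpha$, with $\abs{J_\alpha-1}\leq CL^{-2}$. Consequently
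\begin{equation}\label{eq:density}
\text{the image of $d\alpha$ under $\alpha\mapsto\nabla S_\alpha(y)$ has density at most $2$.}
\end{equation}
This holds for almost every $y\in D^*$, hence by continuity for all. In particular $d\alpha$ has bounded mass. Define the stable graphs, $J_\beta$ and $d\beta$ in the same way.

By~\eqref{eq:hess} and Proposition~\ref{prop:trans}, if the graphs $\alpha$ and $\beta$ come within $L^{-2}$ of each other then
\begin{equation}\label{eq:transversal}
\nabla^2S_\alpha(y)-\nabla^2S_\beta(y')\geq c/L\qquad\text{for all }y,y'\in D^* .
\end{equation}

Let $\chi_D$ be a cutoff with values in $[0,1]$ and Lipschitz constant $CL^6$. We require it to be supported in $D$ at distance $L^{-6}$ from $\partial D$, and to equal one outside a proportion $C/L$ of $D$. Put $F(\alpha,s):=(\omega h)(y_D,\nabla S_\alpha(y_D),s)$. Replace $\omega h$ by the function equal to
\[
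\chi_D(y)\,J_\alpha(y)^{-1}F(\alpha,s+S_\alpha(y))
\]
over the graph $\alpha$, and to zero off the graphs. By $u$-regularity and Proposition~\ref{prop:trans} the error in $L^2$ is at most $CL^{-c}$. Replace $\omega h'$ likewise, using a function $F'(\beta,s)$. Since $\epsilon$ is much smaller than $L^{-6}$, different cubes do not interact under $P_\epsilon$. There are at most $L^C$ cubes, and we fix one.

Translate the first function by $\mathbf a=(a,a')$ in $(y,\eta)$, where $\abs{\mathbf a}\leq C\epsilon$, and take Fourier transforms in $s$. At frequency $b$, the inner product in $(y,\eta)$ of the two functions is
\[
\iint\hat F(\alpha,b)\overline{\hat F'(\beta,b)}\,k_{b,\mathbf a}(\alpha,\beta)\,d\alpha\,d\beta,
\]
where
\[
k_{b,\mathbf a}(\alpha,\beta):=\frac{\chi_D(y+a)\chi_D(y)\,e^{ib(S_\alpha(y+a)-S_\beta(y))}}{\det\bigl(\nabla^2S_\alpha(y+a)-\nabla^2S_\beta(y)\bigr)} .
\]
Here $y\in D$ solves $\nabla S_\alpha(y+a)-a'=\nabla S_\beta(y)$. The solution is unique by~\eqref{eq:transversal}, and the kernel is zero if there is none. To verify the formula, convolve one function in $\eta$ with an approximate identity, insert the two disintegrations, change variables from $y$ to $\nabla S_\alpha(y+a)-\nabla S_\beta(y)$, and pass to the limit.

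By~\eqref{eq:transversal} the solution $y$ is $CL$-Lipschitz in $\mathbf a$. Writing $k_b:=k_{b,0}$, we get
\begin{equation}\label{eq:shift}
\abs{k_b}\leq L^C,\qquad\abs{k_{b,\mathbf a}-k_b}\leq L^C(1+\abs b)\epsilon .
\end{equation}
The following estimate is where the contact structure produces cancellation. It is proved in Section~\ref{sec:main}.

\begin{prop}\label{prop:main}
The operator $L^2(d\alpha)\to L^2(d\beta)$ with kernel $k_b$ has norm at most $L^C(1+\abs b)^{-1/64}$.
\end{prop}

Smoothing in $s$ multiplies by $j(\sqrt\epsilon\,b)$, where $j$ is a Schwartz function with $j(0)=1$. So at frequency $b$ the operator $1-P_\epsilon$ is represented by an average over $\mathbf a$ of the kernels
\[
\bigl(1-j(\sqrt\epsilon\,b)\bigr)k_b+j(\sqrt\epsilon\,b)(k_b-k_{b,\mathbf a}).
\]
By Proposition~\ref{prop:main} and~\eqref{eq:shift} their norms are at most $L^C\epsilon^{1/128}$, uniformly in $b$. Plancherel's theorem now gives
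\[
\abs{\ip{(1-P_\epsilon)\omega h}{\omega h'}}\leq CL^{-c}+L^C\epsilon^{1/128}.
\]
Taking $L$ to be a sufficiently small power of $1/\epsilon$ proves Proposition~\ref{prop:insert}.

\section{The Main Estimate}\label{sec:main}

We prove Proposition~\ref{prop:main}. By~\eqref{eq:shift} and complex conjugation we may assume that $b$ exceeds a large fixed power of $L$. The fourth power of the operator norm is at most
\[
\int k_b(\alpha,\beta)\overline{k_b(\alpha',\beta)}\,k_b(\alpha',\beta')\overline{k_b(\alpha,\beta')}\,d\alpha\,d\beta\,d\alpha'd\beta' .
\]
Fixing $\alpha'$ and $\beta'$, we see that it suffices to prove
\begin{equation}\label{eq:cut}
\Bigl|\iint F(\alpha)F'(\beta)k_b(\alpha,\beta)\,d\alpha\,d\beta\Bigr|\leq L^Cb^{-1/16}
\qquad\text{whenever }\abs F,\abs{F'}\leq1 .
\end{equation}

Let $\ell:=b^{-7/16}$ and $\lambda:=b\ell^2=b^{1/8}$. We localise the intersection point of $\alpha$ and $\beta$ by a smooth partition of unity $\sum\varpi((z-z_0)/\ell)=1$, indexed by $z_0=(y_0,\eta_0)\in\ell\mathbb Z^{2m}$. There are $O(\ell^{-2m})$ relevant $z_0$, and we fix one. Put
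\begin{gather*}
p_\alpha:=\frac{\nabla S_\alpha(y_0)-\eta_0}\ell,\qquad H_\alpha:=\nabla^2S_\alpha(y_0),\\
Q_\alpha(\xi):=\ip{p_\alpha}\xi+\tfrac12\ip{H_\alpha\xi}\xi ,
\end{gather*}
and similarly for $\beta$. Only graphs with $\abs{p_\alpha},\abs{p_\beta}\leq C$ contribute, and we restrict to these. By~\eqref{eq:density} the measures $d\tilde\alpha:=\ell^{-m}d\alpha$ and $d\tilde\beta:=\ell^{-m}d\beta$ then have bounded mass. We must show that the localised integral, taken with respect to these measures, is at most $L^C\lambda^{-1/2}$.

Since $L^3\ell\lambda^3$ is small, for $\abs\xi\leq C\lambda$ we have $y_0+\ell\xi\in D^*$ and
\begin{equation}\label{eq:taylor}
\bigl|\ell^{-1}\bigl(\nabla S_\alpha(y_0+\ell\xi)-\eta_0\bigr)-\nabla Q_\alpha(\xi)\bigr|\leq\lambda^{-1}.
\end{equation}
Let $d\mathbf g:=e^{-\abs\xi^2/2}d\xi$.

\begin{lem}\label{lem:gauss}
If $\abs F\leq1$ then
\[
\int\Bigl|\int F(\alpha)e^{i\lambda Q_\alpha(\xi)}d\tilde\alpha\Bigr|^2d\mathbf g\leq C\lambda^{-(m+1)/2}.
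\]
The same holds for the stable graphs.
\end{lem}
\begin{proof}
For two graphs $\alpha,\alpha'$ let $Q:=Q_\alpha-Q_{\alpha'}$. In a suitable orthonormal basis $Q=\sum_j(p_j\xi_j+\frac12h_j\xi_j^2)$. We claim that $\min\abs{h_j}\leq1/\lambda$. Otherwise~\eqref{eq:taylor} and Brouwer's theorem give $\xi$ with $\abs\xi\leq C\lambda$ such that $\nabla S_\alpha=\nabla S_{\alpha'}$ at $y_0+\ell\xi$. Distinct graphs are disjoint, so $\alpha=\alpha'$ and $Q=0$, a contradiction.

Put $m_j:=1+\lambda^2h_j^2$. Two Gaussian integrations give
\begin{align*}
\Bigl|\int e^{i\lambda Q}\,d\mathbf g\Bigr|&=(2\pi)^{m/2}\prod_jm_j^{-1/4}e^{-\lambda^2p_j^2/(2m_j)},\\
\int e^{-\lambda^2\abs{\nabla Q}^2/2}\,d\mathbf g&=(2\pi)^{m/2}\prod_jm_j^{-1/2}e^{-\lambda^2p_j^2/(2m_j)}.
\end{align*}
By the claim, the first quantity is at most $C\lambda^{(m-1)/2}$ times the second. For fixed $\alpha'$ and $\abs\xi\leq\lambda$, \eqref{eq:density} and~\eqref{eq:taylor} give $\int e^{-\lambda^2\abs{\nabla Q(\xi)}^2/2}d\tilde\alpha\leq C\lambda^{-m}$. The range $\abs\xi>\lambda$ has $\mathbf g$-measure $O(\lambda^{-m})$. Expanding the square in the statement completes the proof.
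\end{proof}

For a pair $\alpha,\beta$ let $Q:=Q_\alpha-Q_\beta$ and $\mathsf H:=H_\alpha-H_\beta$. By~\eqref{eq:transversal}, $\mathsf H\geq c/L$. Let $\xi_*$ be the critical point of $Q$. If the pair contributes, the graphs meet over $y_0+\ell\xi_*+O(L^C\ell^2)$. Conversely they do meet there whenever $\abs{\xi_*}\leq C$. We absorb the factor $\chi_D(y_0)^2e^{ib(S_\alpha-S_\beta)(y_0)}$ into $F$ and $F'$. Up to an error $O(L^C\lambda\ell)$, the localised kernel is then
\[
A\,e^{i\lambda Q(\xi_*)},\qquad\text{where}\quad A:=\frac{\varpi(\xi_*,\nabla Q_\alpha(\xi_*))}{\det\mathsf H}.
\]
On the support of $A$ the point $\xi_*$ is bounded, and a Gaussian integration gives
\begin{gather*}
\lambda^{m/2}\int e^{i\lambda Q}\,d\mathbf g=e^{i\lambda Q(\xi_*)}\bigl(A_0+O(L^C/\lambda)\bigr),\\
A_0:=(2\pi)^{m/2}e^{i\pi m/4}(\det\mathsf H)^{-1/2}e^{-\abs{\xi_*}^2/2}.
\end{gather*}
So, with an error $O(L^C/\lambda)$, the localised kernel is $(A/A_0)\,\lambda^{m/2}\int e^{i\lambda Q}d\mathbf g$.

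The quotient $A/A_0$ is a function of the finitely many parameters $p_\alpha$, $H_\alpha$, $p_\beta$, $H_\beta$. It extends to a smooth function with bounded support, each of whose derivatives is bounded by a power of $L$. By Fourier inversion it is a superposition, of total mass at most $L^C$, of products of a unimodular function of $\alpha$ and a unimodular function of $\beta$. We absorb these into $F$ and $F'$ as well. The Cauchy--Schwarz inequality in $\xi$ and Lemma~\ref{lem:gauss} bound the localised integral by $L^C\lambda^{m/2}\lambda^{-(m+1)/2}=L^C\lambda^{-1/2}$. This proves~\eqref{eq:cut}, and with it Proposition~\ref{prop:main}.

\section{Rate of Mixing}\label{sec:rate}

We first extend the information in~\eqref{eq:ergodic} from frequency zero to all frequencies. Write $U_t=\int e^{itx}\,dE(x)$ and let $\sigma_f:=\norm{E(\cdot)f}^2$ be the spectral measure of $f$.

\begin{lem}\label{lem:spectral}
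If $\mu(f)=0$ and $\norm f_{\cC^1}\leq1$, then $\sigma_f([x-r,x+r])\leq Cr^c$ for all $x\in\bR$ and $r>0$.
\end{lem}
\begin{proof}
Suppose not. Then for each $n$ there are $f,x,r$, whose index $n$ we suppress, such that $\mathsf m(r):=\sigma_f([x-r,x+r])\geq nr^{1/n}$. Replace $r$ by a point of $[r,\infty)$ at which $\mathsf m(s)s^{-1/n}$ is maximal. The lower bound persists, so $r\leq n^{-n}$. In addition $\mathsf m(Ar)\leq A^{1/n}\mathsf m(r)$ for all $A\geq1$.

Put $T:=1/(nr)$ and $\delta:=\mathsf m(r)^{1/2}$. As $n\to\infty$, both $n$ and $1/\delta$ are $T^{o(1)}$. Let
\[
e_n:=\delta^{-1}E([x-r,x+r])f,\qquad f^\pm:=\frac1T\int_T^{2T}e^{\mp ixt}\,U_{\pm t}f\,dt .
\]
At the spectral point $x'$, the multiplier defining $f^\pm$ is within $2/n$ of $1$ if $\abs{x'-x}\leq r$. It is always at most $\min(1,2nr/\abs{x'-x})$ in modulus. The range $r<\abs{x'-x}\leq n^2r$ has mass at most $(n^{2/n}-1)\delta^2$, and the range beyond it contributes $O(n^{-2}\delta^2)$ to the squared norm. Hence
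\begin{equation}\label{eq:approx}
\norm{f^\pm/\delta-e_n}\to0 .
\end{equation}

We claim that $\abs{e_n}\to1$ in $L^2$. Choose $\epsilon=T^{-o(1)}$ so small that the bound in Proposition~\ref{prop:insert} is $o(\delta^2)$. By~\eqref{eq:regular}, that proposition applies to $f^+$ and $f^-$. With~\eqref{eq:approx} it gives $\ip{\cK_\epsilon e_n}{e_n}\to1$. As $\cK_\epsilon$ is a contraction, $\norm{\cK_\epsilon e_n-e_n}\to0$. The function $\abs{\cK_\epsilon e_n}^2$ has $\cC^1$ norm $T^{o(1)}$, so~\eqref{eq:ergodic} shows that $A_T\abs{e_n}^2\to1$ in $L^1$. On the other hand $\norm{U_te_n-e^{ixt}e_n}\leq1/n$ for $\abs t\leq T$, so $A_T\abs{e_n}^2-\abs{e_n}^2\to0$ in $L^1$. The claim follows.

Let $h_n^\pm:=f^\pm/\max(\delta,\abs{f^\pm})$. By the claim and~\eqref{eq:approx}, $\norm{h_n^\pm-e_n}\to0$. Now fix a small $\epsilon$ and an integer $j\geq1$. By~\eqref{eq:regular}, for large $n$ the powers $(h_n^+)^j$ and $(h_n^-)^j$ are $u$-regular and $s$-regular at level $1/\epsilon$. With $j=1$, Proposition~\ref{prop:insert} gives $\limsup_n\norm{e_n-\cK_\epsilon e_n}^2\leq C\epsilon^c$. Each $\cK_\epsilon$ is compact, so a subsequence of $(e_n)$ converges in $L^2$.

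The limit $e$ is an eigenfunction of the flow with $\abs e=1$ and $\mu(e)=0$. By ergodicity its eigenvalue is nonzero. So the powers $e^j$ are orthonormal, and $\cK_\epsilon e^j\to0$ as $j\to\infty$. But Proposition~\ref{prop:insert} gives $\abs{1-\ip{\cK_\epsilon e^j}{e^j}}\leq C\epsilon^c$ for every $j$. This is a contradiction for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use an inequality of Strichartz~\cite{St}:
\[
\frac1T\int_T^{2T}\abs{\ip{U_tf}g}^2dt\leq C\norm g^2\sup_x\sigma_f([x-T^{-1},x+T^{-1}]).
\]
It follows by majorising the time window by a Gaussian and applying Schur's test. Let $\Pi$ be the projection onto constants. Apply this inequality and Lemma~\ref{lem:spectral} to the sections of the kernel of $\cK_\epsilon$, with their means removed. For the Hilbert--Schmidt norm we obtain
\[
\frac1T\int_T^{2T}\norm{\cK_\epsilon(U_t-\Pi)\cK_\epsilon}_{\rm HS}^2\,dt\leq\epsilon^{-C}T^{-c}.
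\]

Given a large time $t$, put $T:=t/4$ and take $\epsilon$ to be a sufficiently small fixed negative power of $T$. Then there is $t_*\in[T,2T]$ with $\norm{\cK_\epsilon(U_{t_*}-\Pi)\cK_\epsilon}\leq\epsilon$. Write $t=2t_1+t_*$, so that $t_1\geq T$.

Let $\norm f_{\cC^1},\norm g_{\cC^1}\leq1$. By~\eqref{eq:regular} the functions $U_{t_1}f$ and $C^{-1}U_{t_*}\cK_\epsilon U_{t_1}f$ are $u$-regular at level $1/\epsilon$. The functions $U_{-t_*-t_1}g$ and $U_{-t_1}g$ are $s$-regular at that level. Two applications of Proposition~\ref{prop:insert} and the choice of $t_*$ give
\begin{align*}
\ip{U_tf}g&=\ip{\cK_\epsilon U_{t_1}f}{U_{-t_*-t_1}g}+O(\epsilon^c)\\
&=\ip{\cK_\epsilon U_{t_*}\cK_\epsilon U_{t_1}f}{U_{-t_1}g}+O(\epsilon^c)\\
&=\ip{\cK_\epsilon U_{t_1}f}1\,\ip{\cK_\epsilon1}{U_{-t_1}g}+O(\epsilon^c).
\end{align*}
The constant function is regular in both senses. So by Proposition~\ref{prop:insert} the last product equals $\mu(f)\overline{\mu(g)}+O(\epsilon^c)$. This is polynomial decay of correlations for $\cC^1$ observables. For H\"older observables it follows by mollifying at a scale which is a small negative power of $t$.
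\end{proof}

\end{document}
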